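\documentclass{amsart}
\usepackage{a4wide,amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{remk}[equation]{Remark}
\newtheorem{exmp}[equation]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
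\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{The exact range of algebraicity for compact module spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a ring spectrum whose homotopy ring has global dimension $d$ and is concentrated in degrees divisible by $N$. By Franke's algebraicity theorem, as proved by Patchkoria and Pstr\k{a}gowski, the homotopy $k$-category of $R$-modules is algebraic if $k+d\le N$. For smooth homotopy rings we show that compact modules remain algebraic when $k+d=N+1$, and that the equivalence is triangulated. For even $E_2$-rings in which the primes below $p$ are invertible, we show that one may take $N=2p-2$ with no sparseness assumption. Finally we prove that the new bound cannot be improved for any $BP\langle n\rangle$ or $E(n)$, $n\geq1$, at any prime. Thus the compact $BP\langle n\rangle$-modules form an algebraic triangulated category if and only if $n\le 2p-3$, and the compact $E(n)$-modules do if and only if $n\le 2p-2$. In particular, compact $ku$-modules are triangulated equivalent to perfect dg modules over $\Z[u]$.
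\end{abstract}

\maketitle

\section{Introduction}
\setcounter{subsection}{1}

Bousfield \cite{B85} classified $K$-local spectra at an odd prime by algebraic invariants, and Wolbert \cite{W98} treated modules over certain ring spectra in a similar way. Franke \cite{F96} proposed that such classifications come from equivalences of homotopy categories.

Let $R$ be a ring spectrum with homotopy ring $A$. Suppose that $A$ has graded global dimension $d$ and is \emph{$N$-sparse}, that is, concentrated in degrees divisible by $N$. Patchkoria \cite{P12} proved that the derived categories $\D(R)$ and $\D(A)$ are equivalent if $d=2$ and $N\geq4$. Patchkoria and Pstr\k{a}gowski \cite[Theorem 8.2]{PP} proved the general statement. They construct an equivalence of homotopy $k$-categories
$$h_k\Mod(R)\simeq h_k\Mod(HA)\qquad\text{for } k+d\le N,$$
where $HA$ is $A$ regarded as a dg ring with zero differential.

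This is the range in which the obstruction groups vanish for dimension reasons. It is natural to ask where algebraicity actually ends for the main examples, the spectra $BP\langle n\rangle$ and $E(n)$, and whether sparseness is needed. We answer the first question completely for compact modules, and we show that for $E_2$-rings sparseness can be dropped.

We write $\Perf(R)$ for the $\infty$-category of compact $R$-modules and $\D^c(R)$ for its homotopy category. We call a graded ring \emph{smooth} if it is commutative, concentrated in even degrees, and either smooth over a subring of $\Q$ or a Lubin--Tate ring $W(F)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$, with $F$ a perfect field of positive characteristic. Throughout, $k\geq1$ and $N\ge2$ is even.

\begin{theo}\label{sparse}
Let $R$ be a ring spectrum whose homotopy ring $A$ is smooth, $N$-sparse and of graded global dimension $d\le N$. Then there is an equivalence
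$$h_{N+1-d}\Perf(R)\simeq h_{N+1-d}\Perf(HA)$$
which commutes with suspension and with homotopy groups. The induced equivalence $\D^c(R)\simeq\D^c(A)$ is triangulated.
\end{theo}

\begin{theo}\label{etwo}
Let $R$ be an $E_2$-ring whose homotopy ring $A$ is smooth of graded global dimension $d$. Let $p$ be a prime such that all smaller primes are invertible in $A$. If $d\le 2p-2$, then the conclusions of \ref{sparse} hold with $N=2p-2$, whether or not $A$ is $N$-sparse. Moreover, $h_k\Mod(R)\simeq h_k\Mod(HA)$ for $k+d\le 2p-2$.
\end{theo}

For a stable $\infty$-category $\C$, we call $h_k\C$ \emph{algebraic} if it is equivalent to $h_k\C'$ for some $\Z$-linear stable $\infty$-category $\C'$, by an equivalence which commutes with suspension on homotopy categories. We do not ask it to preserve triangles, and $\C'$ is arbitrary.

If $A=\pi_*R$ is $(2p-2)$-sparse, the first $k$-invariant of the spectrum $\tau_{\ge0}R$ restricts along the unit to a class
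$$v_1(R)\in H^{2p-1}(H\Z;(A_{2p-2})_{(p)})\cong A_{2p-2}/p .$$
For complex oriented $R$ this is the usual element $v_1$, up to a unit.

\begin{theo}\label{negative}
Let $R$ be a ring spectrum whose homotopy ring $A$ is commutative and $(2p-2)$-sparse. Suppose that $A$ contains a regular sequence $p,a_1,\dots,a_{d-1}$ of homogeneous elements with $v_1(R)\notin(p,a_1,\dots,a_{d-1})$. If $k+d\geq 2p$, then neither $h_k\Perf(R)$ nor $h_k\Mod(R)$ is algebraic.
\end{theo}

Together these results give an exact answer.

\begin{coro}\label{exact}
Let $p$ be any prime and $n\geq1$. Give $BP\langle n\rangle$ and $E(n)$ any $E_1$-structures inducing the usual products on homotopy groups. Then
\begin{enumerate}
\item[(i)] $h_k\Perf(BP\langle n\rangle)$ is algebraic if and only if $k+n\le 2p-2$;
\item[(ii)] $h_k\Perf(E(n))$ is algebraic if and only if $k+n\le 2p-1$.
\end{enumerate}
In particular, $\D^c(BP\langle n\rangle)$ is an algebraic triangulated category if and only if $n\le 2p-3$, and $\D^c(E(n))$ is one if and only if $n\le 2p-2$.
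\end{coro}

The first new case of \ref{sparse} with $d=N$ is connective complex $K$-theory. We get a triangulated equivalence $\D^c(ku)\simeq\D^c(\Z[u])$ without inverting any prime. For the categories of all modules over $BP\langle n\rangle$ or $E(n)$, the results of \cite{PP} and \ref{negative} leave only the case $k+d=2p-1$, which we do not settle (see \ref{open}).

We use the Goerss--Hopkins tower in the form of \cite{PV,PP}, and Barkan's description \cite{Ba22} of modules over a square-zero extension. The first difference between $R$ and $HA$ is a topological Hochschild class $\kappa$. For sparse rings it is a version of Sagave's universal Toda bracket \cite{S08}. Among related results, Barkan \cite{Ba23} treats Lubin--Tate spectra by writing them as Thom spectra over sparse rings. Rizzardo, Symons and Van den Bergh \cite{RSV} obtain triangulated equivalences from partial formality of $A_\infty$-categories. Different notions of algebraicity are compared in \cite{IRW}.

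Our results rest on two facts about $\kappa$. Its component in the top group $\Ext^d$ vanishes on finitely generated modules, by a d\'evissage. One dimension higher, $\kappa$ is detected by a finite module, which we obtain from a class in algebraic $K$-theory. The passage from a $K$-theory class to a module is taken from Roberts and Srinivas \cite{RS}, who used it to explain the example of Dutta, Hochster and McLaughlin \cite{DHM}.

The paper is organized as follows. Section \ref{prelim} sets up the obstruction theory and defines $\kappa$. In Section \ref{equiv} we construct the equivalence, show that it preserves triangles, and prove \ref{sparse} and \ref{etwo}. In Section \ref{sharp} we construct the finite module and prove \ref{negative} and \ref{exact}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}\label{notation}

A ring spectrum is an $E_1$-algebra. The $\infty$-category $h_k\C$ is obtained from $\C$ by $(k-1)$-truncating the mapping spaces. For a graded module $M$ we put $M[1]_w=M_{w-1}$ and $M(j)=M[-j]$. Homotopy rings are commutative and concentrated in even degrees. Modules, ideals and $\Ext$-groups over them are graded.

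For a graded ring $A$ and a bimodule $V$, we write $\THH^r(A;V)$ for the group of homotopy classes of maps $A\to\Sigma^rV$ of bimodules in graded spectra. If the two actions on $V$ agree, these are the $A$-linear maps $\THH(A)\to\Sigma^rV$. For $r\geq3$ they are also the derivations of $A$ with values in $\Sigma^{r-1}V$. A class $\kappa\in\THH^r(A;A(j))$ gives a natural map $\kappa_M\colon M\to\Sigma^rM(j)$ on the derived category of graded $A$-modules, and on diagrams in it.

We use B\"okstedt's calculations \cite{Bo}. The only non-zero groups $\THH_*(\Z)$ are $\THH_0=\Z$ and $\THH_{2i-1}=\Z/i$. For a perfect field $F$ of positive characteristic, $\THH_*(F)$ is concentrated in even degrees.

We also use the cobar construction on an exterior coalgebra as a cofibrant model for the dg ring $\Z[y_1,\dots,y_m]$, with the $|y_i|$ even. It is free on generators $y_I$, for $\emptyset\ne I\subseteq\{1,\dots,m\}$, and
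\begin{equation}\label{koszul}
|y_I|=|I|-1+\sum_{i\in I}|y_i|,\qquad dy_I=\sum\pm[y_J,y_K].
\end{equation}
The sum runs over the unordered decompositions of $I$ into two non-empty subsets.

\subsection{Filtered spectra}\label{filtered}

Let $\Fil$ be the symmetric monoidal $\infty$-category of decreasing filtered spectra. These are the graded modules over the unit $\one=\Sph[\tau]$, where $\tau$ has weight $-1$. Put $\one_j=\one/\tau^j$. Modules over $\one_1$ are graded spectra.

Call $Y\in\Fil$ connective if each $Y_w$ is $w$-connective. The heart of this $t$-structure is the category of graded abelian groups. Its shift $[1]$ is given by tensoring with $\one[1]$, the filtered spectrum which is $S^1$ in weights $\le1$ and zero above. Using the monoidal shearing equivalence of graded spectra, we identify modules over a ring $A$ in the heart with the derived $\infty$-category of graded $A$-modules.

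For a spectrum $X$ let $\nu X=(\tau_{\ge w}X)_w$. The functor $\nu$ is lax symmetric monoidal, $\nu\Sigma X=(\nu X)[1]$, and $\nu X/\tau=\pi_*X$. For a ring spectrum $R$ with homotopy ring $A$ put
$$R_j=\nu R\otimes\one_j .$$
These are the Postnikov truncations of $\nu R$, and $R_1=A$. Let $\M_j(R)$ be the $\infty$-category of connective $R_j$-modules $Y$ such that $A\otimes_{R_j}Y$ lies in the heart. That object is then $\pi_0Y$.

The connective $\nu R$-modules whose reduction modulo $\tau$ lies in the heart are exactly the modules $\nu X$. Since Postnikov towers converge,
\begin{equation}\label{tower}
\Mod(R)\simeq\lim_j\M_j(R),
\end{equation}
compare \cite{PV,PP}. If $A$ is Noetherian of finite global dimension, then $\Perf(R)$ corresponds to the objects with finitely generated $\pi_0$.

\subsection{Categories of nullhomotopies}\label{null}

Let $\M$ be an $\infty$-category and $G$ a functor from $\M^{\rm op}\times\M$ to connective spectra. Let $\theta$ be a point of the end of $\Omega^\infty G$. The pairs $(Y,g)$ with $g\in\Omega^\infty G(Y,Y)$ form an $\infty$-category over $\M$, with two sections $\theta$ and $0$. Let $\M^\theta$ be their equalizer.

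An object of $\M^\theta$ is an object $Y$ with a nullhomotopy of $\theta_Y$. A morphism is a map $Y\to Y'$ with a homotopy between the two induced nullhomotopies in $G(Y,Y')$. The construction is functorial in $(G,\theta)$. In particular, a homotopy $\theta\simeq\theta'$ induces an equivalence $\M^\theta\simeq\M^{\theta'}$ over $\M$.

\begin{lem}\label{connective}
Let $G\to G'$ have $(k+2)$-connective fibre $F$, and let $\theta'$ be the image of $\theta$. Then $\M^\theta\to\M^{\theta'}$ is essentially surjective and has $k$-connective fibres on mapping spaces. Hence it is an equivalence on $h_k$.
\end{lem}

\begin{proof}
Nullhomotopies lift because $\pi_0F=0$. The fibres on mapping spaces are non-empty because $\pi_1F=0$, and they are torsors under $\Omega^{\infty+2}F$.
\end{proof}

Let $\Lambda\to\bar\Lambda$ be a square-zero extension of connective algebras in $\Fil$, with connective ideal $I$ and derivation $\partial\colon L\to\Sigma I$. Here $L$ is the fibre of $\bar\Lambda\otimes\bar\Lambda\to\bar\Lambda$. Composing $\Sigma\partial$ with the boundary map $\bar\Lambda\to\Sigma L$ gives a bimodule map $\theta\colon\bar\Lambda\to\Sigma^2I$.

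By the connective form of the main theorem of \cite{Ba22}, connective $\Lambda$-modules are equivalent to connective $\bar\Lambda$-modules $Y$ equipped with a nullhomotopy of $\theta_Y\colon Y\to\Sigma^2I\otimes_{\bar\Lambda}Y$.

The map $R_{j+1}\to R_j$ is such an extension (see \ref{difference}), with ideal $\Sigma^jA(j)$. Therefore
\begin{equation}\label{step}
\M_{j+1}(R)\simeq\M_j(R)^{\theta},\qquad
G(Y,Y')=\tau_{\ge0}\RHom_A(\pi_0Y,\Sigma^{j+2}\pi_0Y'(j)).
\end{equation}
We have $\pi_iG=\Ext_A^{j+2-i}(\pi_0Y,\pi_0Y'(j))$ for $i\ge0$. So $G$ is $(j+2-d)$-connective if $A$ has global dimension $d$. All of this is compatible with $[1]$, and with tensoring the rings with a further connective algebra in $\Fil$.

\subsection{The difference class}\label{difference}

Let $Q$ be the truncation of $\one_j\otimes_{\one_{j+1}}\one_j$ to $\tau$-degrees $\le j$. The augmentation ideal of $Q\to\one_j$ is concentrated in $\tau$-degree $j$. So $Q$ is the trivial square-zero extension $\one_j\oplus\Sigma\tau^j\one_1$ of commutative algebras. Inspecting each degree gives $\one_{j+1}=\one_j\times_Q\one_j$. One of the two maps $\one_j\to Q$ is the trivial section, and we call the other one $\delta$.

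Tensoring this square with $R_{j+1}$ exhibits $R_{j+1}\to R_j$ as a square-zero extension. It is determined by an equivalence of $Q$-algebras over $R_j$,
\begin{equation}\label{glue}
\delta^*R_j\simeq R_j\oplus\Sigma^{j+1}A(j).
\end{equation}
Its derivation $\partial_R$ is the restriction of this equivalence to $R_j$. We write $\theta_R$ for the associated bimodule map.

\begin{lem}\label{kappa}
Let $e\colon R_j\simeq(HA)_j$ be an equivalence of $\one_j$-algebras inducing the identity of $A$. There is a class $\kappa\in\THH^{j+2}(A;A(j))$ with
$$\partial_R\simeq\partial_{HA}+\kappa\circ q,\qquad \theta_R\simeq\theta_{HA}+\kappa\circ q,$$
where $q\colon R_j\to A$ is the projection. If $\kappa=0$, then $e$ extends to an equivalence $R_{j+1}\simeq(HA)_{j+1}$ of $\one_{j+1}$-algebras.
\end{lem}

\begin{proof}
The equivalences (\ref{glue}) for $R$ and $HA$ differ by an automorphism of the $Q$-algebra $R_j\oplus\Sigma^{j+1}A(j)$ over $R_j$. By adjunction, this is a $\one_j$-linear derivation of $R_j$ with values in $\Sigma^{j+1}A(j)$. By base change along $\one_j\to\one_1$, it is a derivation $\kappa$ of the graded ring $A$. Composing with the automorphism adds $\kappa\circ q$ to the derivation. If $\kappa=0$, the two gluing equivalences are homotopic.
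\end{proof}

\begin{defi}
We call $R$ \emph{$N$-formal} if there is an equivalence $R_N\simeq(HA)_N$ of $\one_N$-algebras inducing the identity of $A$.
\end{defi}

If $A$ is $N$-sparse, then $\THH^*(A;A(j))=0$ for $0<j<N$, for reasons of weight. Hence $R$ is $N$-formal.

\section{The equivalence}\label{equiv}

\subsection{Formulation of the main result}

We deduce \ref{sparse} and \ref{etwo} from the following statement.

\begin{theo}\label{formal}
Let $R$ be $N$-formal, with smooth homotopy ring $A$ of graded global dimension $d\le N$. Put $k=N+1-d$. Then there is an equivalence $\Phi\colon h_k\Perf(R)\to h_k\Perf(HA)$ which commutes with suspension and with homotopy groups, and which is triangulated on homotopy categories.
\end{theo}

We keep these hypotheses until the end of \ref{triangles}. Let $\kappa\in\THH^{N+2}(A;A(N))$ be the class of \ref{kappa}, and let $\A$ be the category of finitely generated $A$-modules. On $\A$ consider
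$$G(M,M')=\tau_{\geq0}\RHom_A(M,\Sigma^{N+2}M'(N)),\qquad E(M,M')=\Ext^d_A(M,M'(N)).$$
The functor $G$ is $(k+1)$-connective, and $\bar G=\tau_{\le k+1}G$ is $\Sigma^{k+1}HE$. Thus $\kappa$ has an image
$$\bar\kappa\in H^{k+1}(\A;E)=\pi_0\int_{\A}\bar G .$$
The group $\Z$ acts on everything through $[1]$. \emph{All ends, cohomology groups and nullhomotopies in this section are taken equivariantly}, which means that we pass to homotopy fixed points. A class which comes from a bimodule map is automatically equivariant.

\subsection{Technical lemmas}

Let $\m$ be a homogeneous prime of height $d$, and let $K=A/\m$. This is a graded field, so it is $K_0$ or $K_0[u^{\pm1}]$. Since $A$ is smooth, either $K_0$ is a number field, or $K_0$ is perfect of characteristic $\ell>0$ and $\ell\notin\m^2A_\m$.

The class $\kappa$ gives a map of $K$-bimodules $K\otimes^L_AK\to\Sigma^{N+2}K(N)$. The top homotopy group of the source is $\Tor_d^A(K,K)$, a shift of $K$. Restricting to it gives the \emph{residue}
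$$\rho(\kappa)\in\THH^{k+1}(K;K(w))$$
for a certain $w$.

\begin{lem}\label{residue}
The residue $\rho(\kappa)$ is zero.
\end{lem}

\begin{proof}
If $K_0$ is a number field, then $\THH^r(K;K(w))=0$ for $r\ge2$.

Otherwise, choose homogeneous regular parameters $\ell,z_2,\dots,z_d$ in the graded localization of $A$ at $\m$. Let $W$ be its quotient by $z_2,\dots,z_d$. Restricting $\kappa$ to the top homotopy group of $W\otimes^L_AW$ gives a class $\kappa'\in\THH^{k+2}(W;W(w))$. We have
$$K\otimes^L_AK=K\otimes^L_W(W\otimes^L_AW)\otimes^L_WK,$$
so $\rho(\kappa)$ is the residue of $\kappa'$ for $W\to K$.

The ring $W_0$ is a discrete valuation ring with uniformizer $\ell$ and residue field $K_0$. Either $(W,K)=(W_0,K_0)$, or $(W,K)$ is obtained from $(W_0,K_0)$ by tensoring with $\Sph[u^{\pm1}]$. In the second case $\THH(\Sph[u^{\pm1}])$ is free of rank two over $\Sph[u^{\pm1}]$, and the residue map splits into two residue maps for $W_0$. It is therefore enough to show that
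$$\rho\colon\THH^i(W_0;W_0)\longrightarrow\THH^{i-1}(K_0;K_0)$$
vanishes for all $i$.

The target is zero for even $i$. The map factors through $\THH^i(W_0;\widehat W_0)$, where $\widehat W_0$ is the $\ell$-adic completion. As $K_0$ is perfect, $W_0\otimes_\Z\THH(\Z)\to\THH(W_0)$ is an $\ell$-adic equivalence. So this group is $\THH^i(\Z;\widehat W_0)$, which is zero for odd $i$.
\end{proof}

For a module $M$ of finite length supported at $\m$, let $F_iM\subseteq M$ be the submodule annihilated by $\m^i$.

\begin{lem}\label{socle}
If $M$ and $M'$ have finite length and are supported at $\m$, then the map
$$\Ext^d_A(M/F_iM,F_iM')\to\Ext^d_A(M,M')$$
is zero.
\end{lem}

\begin{proof}
The functor $M^\dagger=\Ext^d_A(M,A)$ is an exact duality on such modules, and $\Ext^d_A(M,M')=M^\dagger\otimes_AM'$. We have $(M/F_iM)^\dagger=\m^iM^\dagger$, while $\m^iF_iM'=0$.
\end{proof}

\begin{prop}\label{vanishing}
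The class $\bar\kappa\in H^{k+1}(\A;E)$ is zero.
\end{prop}

\begin{proof}
\emph{Reduction to finite length.} The module $\Ext^d_A(M,M')$ is finitely generated and supported at homogeneous primes of height $d$. So $E$ is the product of its localizations $E_\m$, and we may treat one $\m$ at a time.

Let $\A_\m\subseteq\A$ consist of the $\m$-power torsion modules, and let $\Gamma$ be the right adjoint of the inclusion. The module $M/\Gamma M$ has projective dimension less than $d$ at $\m$. Hence $E_\m(M,M')=E(\Gamma M,M')$. By adjunction,
$$H^*(\A;E(\Gamma-,-))\cong H^*(\A_\m;E).$$
It suffices to show that $\bar\kappa$ vanishes on $\A_\m$.

\emph{Reduction to vector spaces.} Define $G^F(M,M')$ like $G(M,M')$, but using derived maps of the diagrams $F_\bullet M$ and $F_\bullet M'$. The diagram $F_\bullet M$ is a finite extension of diagrams which are zero below some $i$ and equal to $\gr_iM$ from $i$ on. So for every diagram $V_\bullet$ of modules, $\RHom(F_\bullet M,V_\bullet)$ is a finite extension of the complexes $\RHom_A(\gr_iM,V_i)$. In particular,
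\begin{equation}\label{top}
\Ext^r(F_\bullet M,V_\bullet)=0\qquad\text{for } r>d .
\end{equation}
Thus $G^F$ is $(k+1)$-connective. Put $E^F=\pi_{k+1}G^F$. There are natural maps
$$E(M,M')\longleftarrow E^F(M,M')\longrightarrow E^{\gr}(M,M'):=\prod_iE(\gr_iM,\gr_iM').$$
Since $\kappa$ acts on filtered objects, it defines a class with coefficients in $E^F$. This class maps to $\bar\kappa$ on the left and to $(\gr_i^*\bar\kappa)_i$ on the right.

By (\ref{top}), the right map is onto. Its kernel is the image of $\Ext^d(F_\bullet M,F_{\bullet-1}M'(N))$. The diagram $F_{\bullet-1}M'$ is a quotient of a finite sum of diagrams which are zero up to some $i$ and equal to $F_iM'$ from $i+1$ on. Derived maps from $F_\bullet M$ to such a diagram are given by $\RHom_A(M/F_iM,F_iM')$. Using (\ref{top}) again, the kernel is generated by the images of the groups $\Ext^d_A(M/F_iM,F_iM'(N))$. By \ref{socle}, it maps to zero in $E(M,M')$.

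Consequently $E^F\to E$ factors through a natural map $E^{\gr}\to E$, and this map sends $(\gr_i^*\bar\kappa)_i$ to $\bar\kappa$. The functors $\gr_i$ take values in $K$-modules. It remains to show that $\bar\kappa$ vanishes on $K$-modules.

\emph{Vector spaces.} For $K$-modules $V$ and $V'$ we have
$$\RHom_A(V,V')=\RHom_K((K\otimes^L_AK)\otimes_KV,V').$$
The projection to $\Ext^d$ is the restriction to the top homotopy group of $K\otimes_A^LK$. So on $K$-modules $\bar\kappa$ is induced by the bimodule map $\rho(\kappa)$, which is zero by \ref{residue}.
\end{proof}

\subsection{Construction of the equivalence}\label{construction}

Let $\M$ be the part of $\M_N(R)=\M_N(HA)$ on which $\pi_0$ is finitely generated. For $j>N$ the functor $G$ in (\ref{step}) is $(j+2-d)$-connective, and $j+2-d\ge k+2$. By \ref{connective}, each of these steps of the tower is an equivalence on $h_k$. The connectivity tends to infinity with $j$, so (\ref{tower}) gives $h_k\Perf(R)\simeq h_k\M^{\theta_R}$.

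Let $\bar\theta_R$ be the image of $\theta_R$ in $\bar G$. Applying \ref{connective} once more, we get
$$h_k\Perf(R)\simeq h_k\M^{\bar\theta_R},\qquad h_k\Perf(HA)\simeq h_k\M^{\bar\theta_{HA}}.$$
By \ref{kappa}, the difference $\bar\theta_R-\bar\theta_{HA}$ is the pullback of $\bar\kappa$ along $\pi_0\colon\M\to\A$. Using \ref{vanishing}, choose a nullhomotopy $b$ of $\bar\kappa$. It gives an equivalence
$$\M^{\bar\theta_R}\simeq\M^{\bar\theta_{HA}},\qquad (Y,s)\mapsto(Y,s-b).$$
Let $\Phi$ be the composite of these three equivalences. It commutes with homotopy groups because it lies over $\A$. It commutes with suspension because $b$ is equivariant and $\nu\Sigma=[1]\nu$.

\subsection{Preservation of triangles}\label{triangles}

For $k=1$ the exactness of $\Phi$ is not formal. We prove it, for all $k$, by running the same obstruction theory for whole triangles.

\emph{Triangles as modules.} On the $\infty$-category of maps of spectra, consider the functors source $X$, target $Y$ and cone $Z$. They are corepresented by the compact generators $(\Sph=\Sph)$, $(0\to\Sph)$ and $(\Sigma^{-1}\Sph\to0)$. Let $\E$ be the spectral category of natural transformations between these three functors. Its non-zero mapping spectra are
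\begin{itemize}
\item three copies of $\Sph$ generated by the identities,
\item two copies of $\Sph$ generated by $f\colon X\to Y$ and $g\colon Y\to Z$,
\item one copy of $\Sigma^{-1}\Sph$ generated by $h\colon Z\to\Sigma X$.
\end{itemize}
By Morita theory, $R\otimes\E$-modules are equivalent to maps of $R$-modules. Under this equivalence $f,g,h$ give the associated distinguished triangle.

Give $X,Y,Z$ the degrees $0,\frac13,\frac23$. Filter the spectrum of maps from $a$ to $a'$ by making it constant in weights $w\le\deg a'-\deg a$ and zero in higher weights. This filtration is multiplicative and defines an algebra $\E^{\rm fil}$ in $\Fil$. Its underlying object consists of five copies of $\one$ and one copy of $\one[-1]$. The algebras $R_j\otimes\E^{\rm fil}$ give a tower as in (\ref{tower}), whose limit is $\Mod(R\otimes\E)$.

In the associated graded of $\E^{\rm fil}$, assign the length $3(\deg a'-\deg a-w)$ to maps $a\to a'$ of weight $w$. Lengths add under composition. The identities have length $0$, and $f,g,h$ have length $1$. So the associated graded is the trivial square-zero extension of its length zero part. It follows that modules over $A\otimes\E^{\rm fil}$ form the derived category of periodic complexes of $A$-modules
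$$C\colon\quad\cdots\to C_X\to C_Y\to C_Z\to C_X[1]\to\cdots,$$
and that $\kappa$ acts on them as it does on diagrams of this shape.

An exact complex $C$ has projective dimension at most $d$ in this category. Indeed, resolve its three images by projectives and apply the horseshoe lemma. This gives a resolution of length at most $d$ by split exact complexes of projectives, and these are projective objects.

\begin{lem}\label{liftb}
Let $C$ be an exact periodic complex in $\A$. There is a nullhomotopy $\beta$ of $\kappa_C$ whose image in $\bar G$ agrees with $b$ on the objects and arrows of $C$.
\end{lem}

\begin{proof}
Insert the images, to obtain a periodic string
$$\cdots\to I_0\to C_X\to I_1\to C_Y\to I_2\to C_Z\to I_0[1]\to\cdots .$$
Let $J$ be the pointed category generated by such a string, subject to the relations that the composites $I_0\to I_1$, $I_1\to I_2$, $I_2\to I_0[1]$ and their translates are zero. The complex $C$ factors through an equivariant pointed functor $J\to\A$.

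No two of the relations share an arrow. So the monomial algebra of $J$ modulo translation has a projective bimodule resolution of length two, indexed by the objects, the arrows and the relations (compare \cite{Bar}). Thus $H^i(J;-)=0$ for $i\geq3$, for coefficients vanishing on the zero object.

The obstructions to lifting $b|_J$ to a nullhomotopy of $\kappa|_J$ lie in $H^i(J;\pi_iG)$ with $i\ge k+2\geq3$. Hence a lift exists. Its restriction to $C$ is the required $\beta$.
\end{proof}

\begin{proof}[End of the proof of \ref{formal}]
Let $T$ be a distinguished triangle of compact $R$-modules, regarded as an $R\otimes\E$-module. Its homotopy groups form an exact complex $C$. Its reduction modulo $\tau^{N+1}$ is a pair $(\bar T,s)$. Here $\bar T$ is a module over $R_N\otimes\E^{\rm fil}=(HA)_N\otimes\E^{\rm fil}$, and $s$ is a nullhomotopy of $\theta_R$ on $\bar T$.

Take $\beta$ as in \ref{liftb}. Then $s-\beta$ is a nullhomotopy of $\theta_{HA}$ on $\bar T$, so $(\bar T,s-\beta)$ is a module over $(HA)_{N+1}\otimes\E^{\rm fil}$. The obstructions to lifting it through the rest of the tower lie in the groups $\Ext^{j+2}(C,C(j))$ of complexes, for $j>N$. These vanish, since $C$ has projective dimension at most $d$.

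We obtain an $HA\otimes\E$-module, that is, a distinguished triangle $T'$ of compact $HA$-modules. Its objects and arrows have the image $(\bar T,s-b)$ in $\M^{\bar\theta_{HA}}$, compatibly with $[1]$. By the definition of $\Phi$, this says that $T'\cong\Phi(T)$ as triangles.
\end{proof}

\subsection{Proof of \ref{sparse} and \ref{etwo}}

Sparse rings are $N$-formal, so \ref{sparse} follows from \ref{formal}. For \ref{etwo} we need the following.

\begin{prop}\label{etwoformal}
Let $R$ be an $E_2$-ring with smooth homotopy ring $A$, in which all primes smaller than $p$ are invertible. Then $R$ is $(2p-2)$-formal.
\end{prop}

\begin{proof}
Suppose that $R_j\simeq(HA)_j$ for some $j<2p-2$. We show that the class $\kappa$ of \ref{kappa} vanishes. This is clear for odd $j$. So we may assume that $r=j+2\le 2p-2$.

We first claim that $\kappa$ is detected by its restrictions along the maps $\Sph[y_1,\dots,y_m]\to A$ given by homogeneous elements $a_1,\dots,a_m$. After inverting the primes below $p$, the map $\THH(\Z)\to\Z$ has $(2p-1)$-connective fibre. Hence $\THH^r(A;A(j))=\HH^r(A;A(j))$. If $A$ is smooth over a subring of $\Q$, this group is $\Hom_A(\Omega^r_A,A(j))$. The claim follows, because $\Omega^r_A$ is generated by the forms $da_1\cdots da_r$.

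If $A$ is a Lubin--Tate ring, put $P=\Z[u_1,\dots,u_{n-1},u]$. The map $\THH(P)\otimes_PA\to\THH(A)$ is an equivalence after reduction to the graded residue field, since $F$ is perfect. As $A$ is complete, $\THH^r(A;A(j))=\THH^r(P;A(j))=\HH^r(P;A(j))$. The claim follows in this case too.

Now fix $a_1,\dots,a_m$. Each $a_i$ defines a map from the free associative algebra on $\one[\,|a_i|\,]$ to $\nu R$. Since $\nu R$ is an $E_2$-algebra, its multiplication is a map of associative algebras. So these maps combine to an algebra map $\one[y_1,\dots,y_m]\to\nu R$ from their tensor product. Let $\varphi$ be its reduction to $R_j\simeq(HA)_j$. By construction $\varphi$ lifts to $R_{j+1}$, so $\varphi^*\partial_R=0$.

The map $\varphi$ also lifts to $(HA)_{j+1}$. Indeed, $(HA)_j$ is the commutative graded dg algebra $A[\tau]/\tau^j$, with zero differential. By (\ref{koszul}), a map into it from the cofibrant model of $\Z[\tau][y_1,\dots,y_m]$ is an arbitrary choice of images of the $y_I$ in the correct degrees and weights. Any such choice lifts to $A[\tau]/\tau^{j+1}$.

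Thus $\varphi^*\partial_{HA}=0$. By \ref{kappa}, the restriction of $\kappa$ to $\Sph[y_1,\dots,y_m]$ vanishes. Hence $\kappa=0$.
\end{proof}

The first part of \ref{etwo} now follows from \ref{formal}. For the second, let $N=2p-2$ and $k+d\le N$. The functor $G$ in (\ref{step}) is then $(k+2)$-connective for all $j\geq N$, with no finiteness condition on the modules. So $h_k\Mod(R)$ and $h_k\Mod(HA)$ are both equivalent to $h_k\M_N(R)$. \qed

\subsection{Examples}

\begin{exmp}[Dimension two]
Every even ring is $2$-sparse. So for every ring spectrum $R$ with smooth homotopy ring $A$ of dimension at most two, there is a triangulated equivalence $\D^c(R)\simeq\D^c(A)$. This applies to $ku$, to the spectra $TMF(m)$ for $m\ge3$, and to Lubin--Tate spectra of height two at the prime $2$. These three examples have $d=N=2$, which is outside the range of \cite{PP}.
\end{exmp}

\begin{exmp}[Large primes]
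Let $R$ be a $p$-local $E_2$-ring with smooth homotopy ring $A$ of dimension at most $2p-2$. Then $\D^c(R)\simeq\D^c(A)$ as triangulated categories, even if $R$ is $2$-periodic. This includes all Lubin--Tate spectra of height $n\le 2p-2$.
\end{exmp}

\section{Sharpness of the bound}\label{sharp}

\subsection{A finite module detecting the first class of $\THH^*(\Z)$}

In this subsection $n=2p$, $B=\Z[x_1,\dots,x_n]$ and $\m=(p,x_1,\dots,x_n)$. Let $c$ be a generator of
$$\THH^{2p}(\Z;\Z)=\Ext(\Z/p,\Z)\cong\Z/p .$$
Since $B=\Z\otimes\Sph[x_1,\dots,x_n]$, the class $c$ gives a natural map $c_X\colon X\to\Sigma^nX$ for complexes over $B$. It does so compatibly over the localizations of $B$ at products of $p$ and the $x_i$.

\begin{prop}\label{module}
There is a finite $\Z^n$-graded $B$-module $M$, annihilated by a power of $\m$, such that $c_M\neq0$ in $\Ext^{n}_B(M,M)$.
\end{prop}

We use that non-connective $K$-theory and $\THH$ are localizing invariants, and that the trace $K\to\THH$ is natural and multiplicative \cite{BGT13,BGT14}. We also use the following results, in which $\eps^2=0$.
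\begin{enumerate}
\item[(a)] The trace $K_{2p-1}(\Z)\to\THH_{2p-1}(\Z)=\Z/p$ is surjective. This is due to B\"okstedt; see \cite{R98}.
\item[(b)] The group $K_{2p}(\Z[\eps],(\eps))$ is finite \cite{AGH}.
\item[(c)] The groups $K_*(\Z[1/p][\eps],(\eps))$ are $\Z[1/p]$-modules \cite{We}.
\end{enumerate}

\begin{proof}
\emph{Step 1: an additive invariant.} Let $B'$ be $\Z$, $B$, or one of their localizations as above. Let $I$ be an ideal generated by some of $p,x_1,\dots,x_n$, and write $\Perf_I$ for perfect complexes supported on $V(I)$.

For $\widetilde X\in\Perf_I(B'[\eps])$ put $X=B'\otimes^L_{B'[\eps]}\widetilde X$. The cofibre sequence $X\to\widetilde X\to X$ of $B'$-modules has a boundary map $\psi\colon X\to\Sigma X$. The exact functor $\widetilde X\mapsto X$ and the natural map $c\psi\colon X\to\Sigma^{n+1}X$ induce the middle arrow in
$$\chi\colon K(\Perf_IB'[\eps])\to\THH(\Perf_IB'[\eps])\to\Sigma^{n+1}\THH(\Perf_IB')\to\Sigma^{n+1}R\Gamma_IB' .$$
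The last arrow comes from $\THH(\Perf_IB')=R\Gamma_I\THH(B')$ and the augmentation $\THH(B')\to B'$.

The map $\chi$ is compatible with localization sequences. On $\pi_0$, it sends the class of $\widetilde X$ to the image of the trace of $c_X\psi$. In particular,
\begin{equation}\label{chizero}
c_X=0\quad\Longrightarrow\quad\chi[\widetilde X]=0 .
\end{equation}

\emph{Step 2: a class over $\Z$.} By (a), choose $\lambda\in K_{2p-1}(\Z)$ with non-zero trace $\lambda_1$. Let $\xi_0$ be the $p$-primary component of the product $\lambda\cdot\{1+\eps\}$ in the finite group $K_{n}(\Z[\eps],(\eps))$.

The map $\THH(\Z[\eps])\to\Sigma\THH(\Z)$ induced by $\psi$ is $\THH(\Z)$-linear. It is the contraction with the derivation $\Z[\eps]\to\Z$, $\eps\mapsto1$. So it sends the trace $d\log(1+\eps)$ of $1+\eps$ to $\pm1$, and the trace of $\xi_0$ to $\pm\lambda_1$.

By (c), $\xi_0$ vanishes over $\Z[1/p]$. It therefore lifts to a class $\xi_1\in K_n(\Perf_p\Z[\eps])$. The map $\THH_{2p-1}(\Perf_p\Z)\to\THH_{2p-1}(\Z)$ is an isomorphism. On the summand $\Sigma^{2p-1}\Z/p$ of $\THH(\Z)$, the map $c\colon\THH(\Z)\to\Sigma^{2p}\Z$ is a non-zero extension class. After applying $R\Gamma_p$, this class becomes an injection $\Z/p\to\Z[1/p]/\Z$. Hence
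$$\chi(\xi_1)=a/p\in H^1_p(\Z)=\Z[1/p]/\Z$$
for some integer $a$ prime to $p$.

\emph{Step 3: passing to $K_0$.} Put $x=x_1\cdots x_n$. Grade $B[\eps]$ by $\Z^n$, giving $\eps$ the same degree as $x$. On graded modules we define $\chi$ by forgetting the grading.

Base change along $\Z[\eps]\to B[x^{-1}][\eps]$, $\eps\mapsto\eps/x$, takes values in graded modules. It commutes with $c$ and multiplies $\psi$ by $x^{-1}$. So the image $\xi_2\in K_n(\Perf^{\gr}_pB[x^{-1}][\eps])$ of $\xi_1$ satisfies
$$\chi(\xi_2)=a/(px)\in H^1_p(B[x^{-1}]).$$

Now apply to $\xi_2$ the boundary maps of the localization sequences for $x_1,\dots,x_n$, one after the other. The $i$-th one passes from the support $(p,x_1,\dots,x_{i-1})$ with $x_i$ inverted to the support $(p,x_1,\dots,x_i)$. We obtain a class $\xi\in K_0(\Perf^{\gr}_\m B[\eps])$. By the compatibility of $\chi$ with localization,
$$\chi(\xi)=\pm\,\frac{a}{p\,x_1\cdots x_n}\ \neq\ 0\qquad\text{in } H^{n+1}_\m(B).$$

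\emph{Step 4: passing to a module.} We recall the argument of \cite{RS} that $K_0(\Perf^{\gr}_\m B[\eps])$ is generated by finite modules of finite projective dimension.

The modules $L_j=B[\eps]/(p^j,x_1^j,\dots,x_n^j)$ are of this kind, since they are resolved by Koszul complexes. For every $\widetilde X$ supported at $\m$ we have
$$\operatorname{colim}_j\RHom(L_j,\widetilde X)=R\Gamma_\m\widetilde X=\widetilde X .$$
Suppose that $\widetilde X$ has homology in degrees $[s,t]$, with $s<t$. Then there is a map to $\widetilde X$ from a finite sum of copies of $\Sigma^sL_j$, with shifted gradings, which is onto on $H_s$. Its cone has homology in degrees $[s+1,t]$. The claim follows by induction.

So there is a finite graded module $\widetilde M$, supported at $\m$ and of finite projective dimension, with $\chi[\widetilde M]\ne0$. The groups $\Tor_i^{B[\eps]}(B,\widetilde M)$ do not depend on $i>0$, and hence they vanish. Thus $B\otimes^L_{B[\eps]}\widetilde M$ is the module $M=\widetilde M/\eps\widetilde M$. By (\ref{chizero}), $c_M\neq0$.
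\end{proof}

\subsection{Proof of \ref{negative}}

Put $N=2p-2$. If $h_k$ is algebraic, then so are the lower homotopy categories. We may therefore assume that $k\le2p-1$. Put $m=2p-1-k$, so that $m\le d-1$ and $m\le N$.

Rename the $2p$ variables of \ref{module} as $y_1,\dots,y_m,t_1,\dots,t_{k+1}$, so that $B=\Z[y,t]$. Collapse the grading to a $\Z$-grading by $|y_i|=|a_i|$ and $|t_i|=0$. Make $A$ a $\Z[y]$-algebra by $y_i\mapsto a_i$.

Since $p,a_1,\dots,a_m$ is regular, $\Tor^{\Z[y]}_{i}(V,A)=0$ for all $i>0$ and all finite $(p,y)$-power torsion modules $V$. Let $M$ be the module of \ref{module}, and consider the $A[t]$-module
$$M_A=A\otimes_{\Z[y]}M .$$
It is concentrated in degrees divisible by $N$. The theorem follows from the next two lemmas, in which $R[t]=R\otimes\Sph[t_1,\dots,t_{k+1}]$.

\begin{lem}\label{realize}
If $h_k\Perf(R)$ or $h_k\Mod(R)$ is algebraic, then there is an $R[t]$-module $X$ with $\pi_*X\cong M_A$.
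\end{lem}

\begin{proof}
Let $\C$ be the $\infty$-category in question, and let $h_k\C\simeq h_k\C'$ with $\C'$ a $\Z$-linear stable $\infty$-category. Let $P\in\C'$ correspond to $R$. Its endomorphism dg ring has homology $A$.

There is a map of dg rings from $\Z[y]$ to this dg ring with $y_i\mapsto a_i$. To construct it, use (\ref{koszul}) and induction on $|I|$. For $|I|=2$, the obstruction to defining the map on $y_I$ is a commutator in $A$. For $3\le|I|\le m\le N$, it lies in a degree congruent to $|I|-2$ modulo $N$. In both cases it vanishes.

The module $M$ has a finite free resolution over $\Z[y]$. So we get an object $M\otimes_{\Z[y]}P$ of $\C'$, with a coherent action of the monoid $\mathbb N^{k+1}$ through the $t_i$. By the vanishing of $\Tor$, the graded maps from $P$ to this object form the $A[t]$-module $M_A$. Transporting it gives a functor $B\mathbb N^{k+1}\to h_k\C$.

The category $B\mathbb N^{k+1}$ is categorically equivalent to the simplicial set $(\Delta^1/\partial\Delta^1)^{k+1}$, which has dimension $k+1$. By the construction of $h_k$ in \cite[2.3.4.12]{HTT}, every map from such a simplicial set to $h_k\C$ lifts to $\C$. The lift is the required module $X$.
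\end{proof}

\begin{lem}\label{norealize}
There is no $R[t]$-module $X$ with $\pi_*X\cong M_A$.
\end{lem}

\begin{proof}
The ring $R$ is $N$-formal. Let $\kappa\in\THH^{2p}(A;A(N))$ be the class of \ref{kappa}.

Suppose that $X$ exists. The groups $\Ext^{j+1}_{A[t]}(M_A,M_A(j))$ vanish for $0<j<N$, by sparseness. So by (\ref{step}), the module $M_A$ has only one lift to $R_N[t]=(HA)_N[t]$. This lift extends to $R_{N+1}[t]$, by means of $X$. It also extends to $(HA)_{N+1}[t]$, by means of the dg module $M_A$ with zero differential. Thus $\theta_R$ and $\theta_{HA}$ both vanish on it, and hence
$$\kappa_{M_A}=0\qquad\text{in}\quad\Ext^{2p}_{A[t]}(M_A,M_A(N))=\Ext^{2p}_B(M,M_A(N)).$$
We now compute this class and find that it is not zero.

Since $M_A$ is $p$-local, the class depends only on the image of $\kappa$ in $\THH^{2p}(\Z[y];A_{(p)}(N))$. By the K\"unneth formula, this group is a sum of groups $\THH^{2p-|I|}(\Z;V_I)$. Here $I$ runs over the subsets of $\{1,\dots,m\}$, and $V_I$ is a homogeneous component of $A_{(p)}$. We have $m<2p$, and $\THH^r(\Z;V)=0$ for $0<r<2p$ and every $\Z_{(p)}$-module $V$. So only $I=\emptyset$ contributes. The image of $\kappa$ is therefore $c\otimes v$ for a unique $v\in A_N/p$.

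To identify $v$, evaluate the formula $\partial_R=\partial_{HA}+\kappa\circ q$ in weight zero. There the extension $R_{N+1}\to R_N$ is $\tau_{[0,N]}R\to HA_0$. So $\partial_R$ is the first $k$-invariant of $\tau_{\geq0}R$, while $\partial_{HA}$ is null. It follows that $v_1(R)$ is the image of $v$ under the map
$$V/p=\THH^{2p}(\Z;V)\longrightarrow H^{2p-1}(H\Z;V)=V/p,\qquad V=(A_N)_{(p)},$$
which sends a derivation to its underlying map of spectra. This map is natural in $V$, so it is multiplication by a scalar. Hence $v\notin(p,a_1,\dots,a_m)$.

The module $M$ is perfect over $B$, and the groups $\Ext^*_B(M,M)$ are finite and $\m$-power torsion. By the vanishing of $\Tor$,
$$\Ext^{2p}_B(M,M_A)=\Ext^{2p}_B(M,M)\otimes_{\Z[y]}A,\qquad \kappa_{M_A}=c_M\otimes v .$$
Let $U$ be the $\Z[y]$-submodule generated by $c_M$. Then $U\otimes_{\Z[y]}A$ injects into this group. Since $c_M\neq0$, there is a surjection $U\to\F_p$ with $c_M\mapsto1$. The induced map
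$$U\otimes_{\Z[y]}A\longrightarrow A/(p,a_1,\dots,a_m)$$
sends $c_M\otimes v$ to $v\neq0$. Thus $\kappa_{M_A}\ne0$, a contradiction.
\end{proof}

\subsection{Examples}

\begin{exmp}[Proof of \ref{exact}]
The rings $\Z_{(p)}[v_1,\dots,v_n]$ and $\Z_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm1}]$ are smooth and $(2p-2)$-sparse. Their graded global dimensions are $d=n+1$ and $d=n$. So \ref{sparse} gives algebraicity for $k+d\le 2p-1$, together with a triangulated equivalence.

The first $k$-invariant of $BP$ is $\beta P^1$, read as $\beta Sq^2$ for $p=2$. By naturality, $v_1(R)$ is a unit multiple of $v_1$ for both spectra. The regular sequence $p,v_1^2,\dots,v_{d-1}^2$ generates an ideal which does not contain $v_1$. So \ref{negative} excludes algebraicity for $k+d\ge2p$.
\end{exmp}

\begin{exmp}[The prime two]
For $p=2$, the sparseness hypothesis in \ref{negative} only says that $A$ is even. The sequence $2,u^2$ shows that $h_2\Perf(ku)$ is not algebraic, although $\D^c(ku)$ is. For a Lubin--Tate spectrum $E_n$ at the prime $2$, the sequence $2,u_1^2,\dots,u_{n-1}^2$ shows that $h_k\Perf(E_n)$ is algebraic if and only if $k+n\le3$. In particular, the bound in \ref{etwo} for compact modules is attained.
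\end{exmp}

\begin{remk}\label{open}
Two questions remain open. First, the proof of \ref{vanishing} uses finite length in an essential way. We do not know whether $h_k\Mod(R)$ is algebraic when $R$ is $BP\langle n\rangle$ or $E(n)$ and $k+d=2p-1$. In particular we do not know whether $\D(ku)$ is algebraic. Second, the proof of \ref{norealize} uses sparseness to exclude twisted lifts at the lower stages of the tower. For odd $p$ it therefore does not apply to $2$-periodic rings.
\end{remk}

\end{document}
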